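\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,parskip}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\pr}{\operatorname{priv}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\SOL}{\mathit{SOL}}

\title{One Window of Scales at a Time:\\ A Golden-Ratio Approximation for Steiner Forest}
\author{Claude}
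\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Steiner Forest problem asks for a cheapest subgraph of an edge-weighted graph that connects each of several given vertex pairs. For its special case Steiner Tree, the approximation factor has stood at $\ln 4+\eps\approx1.386$ since [Byrka, Grandoni, Rothvo{\ss}, and Sanit\`a, 2010].

For Steiner Forest, the factor $2$ of Agrawal, Klein, and Ravi was first beaten by [Ahmadi, Gholami, Hajiaghayi, Jabbarzade, and Mahdavi, 2025], who obtained $2-10^{-11}$. It was then lowered to $1.994$ by [Gupta and Traub, 2025].

We give a deterministic polynomial-time algorithm for Steiner Forest with approximation factor $\frac{1+\sqrt5}{2}+\eps\approx1.618$. One of its components, used alone, gives the factor $1+1/\e+\eps\approx1.368$ for Steiner Tree, which improves on $\ln4$. Both algorithms cut moat growing into windows of scales and solve covering programs over constant-size terminal sets within each window.
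\end{abstract}

\tableofcontents

\section{Introduction}

An instance of the Steiner Forest problem consists of an undirected graph with nonnegative edge costs and a list of vertex pairs, called demands. A solution is a set of edges that connects the two vertices of every demand, and we want one of least cost. In this work, we lower the approximation factor for this problem from $1.994$ to less than $1.619$.

Steiner Tree is the case in which all terminals must be connected to one another. It is NP-hard to approximate within $96/95$~\cite{CC08}. Zelikovsky~\cite{Zel93} gave the first factor below $2$, and a series of combinatorial algorithms led to the factor $1.55$ of Robins and Zelikovsky~\cite{RZ05}. Byrka, Grandoni, Rothvo{\ss}, and Sanit\`a~\cite{BGRS13} reached $\ln4+\eps$ by iterative randomized rounding, and Traub and Zenklusen~\cite{TZ22} matched this by local search. We know of no better factor.

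Progress on Steiner Forest came much later. The primal-dual algorithm of Agrawal, Klein, and Ravi~\cite{AKR95}, generalized by Goemans and Williamson~\cite{GW95}, has factor $2$, as does Jain's iterative rounding~\cite{Jai01}. Ahmadi, Gholami, Hajiaghayi, Jabbarzade, and Mahdavi~\cite{AGH25} obtained $2-10^{-11}$ by combining a local search on moats, an extension of their growth, and \emph{autarkic pairs}. Gupta and Traub~\cite{GT25} replaced the local search by a relative greedy algorithm and added autarkic triples. Their factor $1.994$ is, to our knowledge, the best previous one.

Our main result is the following, where $\varphi=(1+\sqrt5)/2$.

\begin{theorem}\label{thm:forest}
For every fixed $\eps>0$, Steiner Forest has a deterministic polynomial-time $(\varphi+\eps)$-approximation algorithm.
\end{theorem}

One of the two procedures behind this theorem also improves the factor for Steiner Tree.

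\begin{theorem}\label{thm:tree}
For every fixed $\eps>0$, Steiner Tree has a deterministic polynomial-time $(1+1/\e+\eps)$-approximation algorithm.
\end{theorem}

One would like the same factor for both problems. We do not achieve this, and it remains open whether Steiner Forest can be approximated within $\ln4$, or even within $3/2$. The degrees of our running times are very large functions of $1/\eps$. We compare our solutions with the integral optimum and claim no bound on any integrality gap.

\paragraph{Other related works.}
Greedy and local search algorithms give constant factors above $2$ for Steiner Forest~\cite{GK15,GGK18}, and planar instances have an approximation scheme~\cite{BHM11}. Byrka, Grandoni, and Traub~\cite{BGT25} introduced a bidirected cut relaxation for Steiner Forest and showed that its gap is at least $3/2$. They round its half-integral points within $16/9$, which Alimi~\cite{Ali26} improved to $8/5$; these roundings do not apply to general instances. For Steiner Tree, the gap of the bidirected cut relaxation is at most $1.898$~\cite{PT26}. Charging an algorithm to the decrease of a reference forest, scale by scale, also appears in the recent analysis of the online greedy algorithm~\cite{GHHJ26}.

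\section{Algorithms and Intuition}

This section is informal and ignores lower-order terms.

Moat growing raises a variable $y_S$ for each current component $S$ that separates a demand. Its solution costs at most $2Y$, where $Y=\sum_Sy_S$. An optimal solution with $d(S)$ edges leaving $S$ costs at least $\sum_Sy_Sd(S)$. The factor $2$ is therefore lost only on moats with $d(S)=1$, the \emph{single-edge sets} of~\cite{AGH25pc,AGH25}. If $Y_1$ is their total growth, then
\begin{equation}\label{eq:intuition}
\OPT\ge 2Y-Y_1 .
\end{equation}

Both of our algorithms are recursive, in the manner of the local ratio technique~\cite{Bar00}. They pass to a cheaper instance and compare the price of doing so with the decrease of the optimum. We write $I_t$ for the instance obtained from $I$ by growing moats until time $t$ and contracting them. The constants $k$ and $M$ depend only on $\eps$.

\begin{algorithm}[ht]
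\caption{Steiner Tree Algorithm}\label{alg:tree}
\textbf{Input:} A Steiner Tree instance $I$.\quad\textbf{Output:} A solution of $I$.
\begin{algorithmic}[1]
\Procedure{SteinerTree}{$I$}
\State \textbf{if} $I$ has a solution of cost $0$ \textbf{then return} it
\State $(J,T)\gets\textsc{Window}(I)$
\State \textbf{if} $J$ has at most $k$ terminals \textbf{then return} an optimal solution of $J$, lifted to $I$
\State $H\gets\textsc{SamplePieces}(J,T,1)$
\State $\SOL\gets\textsc{SteinerTree}(J_{T+T/\eps})$
\State \Return $\SOL$, lifted to $J_T$, then to $J$ using $H$, then to $I$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{Main Algorithm}\label{alg:main}
\textbf{Input:} A Steiner Forest instance $I$ and a depth $h$.\quad\textbf{Output:} A solution of $I$.
\begin{algorithmic}[1]
\Procedure{Main}{$I,h$}
\State \textbf{if} $h=0$ or $I$ has a solution of cost $0$ \textbf{then return} the moat growing solution
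\State $(J,T)\gets\textsc{Window}(I)$
\State $H\gets\textsc{SamplePieces}(J,T,1/2)$
\State $\SOL_0\gets\textsc{Main}(J_T,h-1)$, lifted to $J$ using $H$
\State $\cX_1,\dots,\cX_M\gets\textsc{AutarkicSets}(J,T)$
\For{$i=1,\dots,M$}
\State $\SOL_i\gets\textsc{Main}(J-\cX_i,h-1)$, plus an optimal Steiner tree for each $X\in\cX_i$
\EndFor
\State \Return the cheapest of $\SOL_0,\dots,\SOL_M$, lifted to $I$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Overview of Techniques}

\paragraph{Windows.}
We stop moat growing at the first time $T$ at which the number of active moats, multiplied by $T$, is small compared with the growth so far. The growth before a constant fraction of $T$ is then negligible, so we contract it. In what remains, the average terminal accounts for growth proportional to $T$. We can thus afford to spend $O(T)$ on each moat that outlives the window, and also on each group of $k$ terminals.

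\paragraph{Piece Sampling.}
A large optimal tree can now be cut into pieces with $O(k)$ terminals each, and the cost of joining the pieces can be ignored. This turns connectivity into covering. We solve a covering program over all pieces, sample from it, and let moat growing finish the solution. Constant-size components are standard for Steiner Tree~\cite{Zel93,BD97}, and \cite{BGRS13} samples them from a linear program. Gupta and Traub~\cite{GT25} measure their benefit against moats. Sampling with a fallback is familiar from facility location~\cite{CS03}.

Sampling for one unit of time costs $\OPT$ and misses each moat with probability $1/\e$, for a total of $\OPT+2Y/\e$. The new saving comes from single-edge sets. Once one piece has served all terminals of such a set, later pieces need not leave it, so we pay for its edge $1-1/\e$ times in expectation rather than once. By~\eqref{eq:intuition}, the total becomes $\OPT+(2Y-Y_1)/\e\le(1+1/\e)\OPT$.

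\paragraph{Autarkic Sets.}
Optimal components with few terminals need another idea. As in~\cite{AGH25,GT25}, if we satisfy all demands separated by a single-edge set, then its edge can be removed from the optimum. We do this for arbitrary sets of at most $k$ terminals and, as in~\cite{AGH25pc}, recurse. Suppose that the target factor is $\alpha$ and that no such set is worth buying. Then $\OPT\ge\alpha Y_1$, and \eqref{eq:intuition} gives $2Y\le(1+1/\alpha)\OPT$. The solution of $\alpha=1+1/\alpha$ is the golden ratio. Since we do not know which moats are single-edge sets, we try a constant number of families, chosen by a second covering program.

\paragraph{Sharing between Scales.}
An optimal edge that we charge in one window may still be needed for longer demands. In~\cite{AGH25,GT25}, the interaction between scales is handled by extending the growth of moats. For Steiner Forest we use no extension. Instead, we show that contracting the moats creates enough cycles for the longer demands to avoid a constant fraction of the charged length.

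\section{Preliminaries}

\paragraph{Graph Notation.}
Graphs are connected and may have parallel edges, and costs are nonnegative rationals. We write $c(B)$ for the cost of an edge set $B$, and $\delta(S)$ for the edges with exactly one end in $S$. The cost of a cheapest tree containing a vertex set $X$ is $\st(X)$, with $\st(\emptyset)=0$. If $|X|$ is bounded by a constant, such a tree can be found in polynomial time~\cite{DW71}.

\paragraph{Problem-Specific Notation.}
A demand is a pair of distinct vertices, and these vertices are \emph{terminals}. An instance $I$ has $n(I)$ terminals and optimal cost $\OPT(I)$. A set \emph{separates} a demand if it contains exactly one of its vertices. For a solution $F$ that is a forest, $\cD(e)$ is the set of demands whose path in $F$ uses the edge $e$.

We say that $I$ \emph{reduces to $I'$ at price $\rho$} if any solution of $I'$ of cost $z$ can be \emph{lifted} in polynomial time to a solution of $I$ of cost at most $z+\rho$. Prices add when reductions are composed.

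We assume that $1/\eps$ is an integer of size at least $200$, and we set $k=\eps^{-2/\eps^2}$. We prove both theorems with $8\eps$ in place of $\eps$.

\begin{lemma}\label{lm:split}
Let $Q$ be a tree and $X$ a nonempty set of its vertices. There are at most $1+|X|/k$ edge-disjoint subtrees $Q_i$ and a partition of $X$ into nonempty sets $X_i\subseteq V(Q_i)$ with $|X_i|\le2k$.
\end{lemma}
\begin{proof}
Root $Q$ and attach a new leaf to each vertex of $X$. While more than $2k$ new leaves remain, take a deepest vertex $v$ with at least $k$ of them in its subtree. Each branch below $v$ holds fewer than $k$, so some union of branches holds between $k$ and $2k$. Split this union off, keeping $v$ in both parts. The final remainder is the last subtree. Assign each $x\in X$ to the subtree holding its new leaf, and delete the new leaves.
\end{proof}

\section{Moat Growing and Windows}

\subsection{Moat Growing as a Reduction}

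We recall the process of~\cite{AKR95,GW95}. It maintains a forest, initially empty, whose components we view as vertex sets. A component $S$ is \emph{active} if it separates a demand, and then its variable $y_S$ grows at unit rate. The \emph{reduced cost} of an edge at time $t$ is
\[
c_t(e)=c(e)-\sum_{S:\,e\in\delta(S)}y_S(t).
\]
An edge of reduced cost $0$ between two components is added to the forest immediately. Let $A_t$ be the forest after all insertions at time $t$, and let $\cA(t)$ be its family of active components. Put $N(t)=|\cA(t)|$ and $Y(t)=\int_0^tN(s)\,ds$. The instance $I_t$ is obtained by contracting the components of $A_t$, discarding loops and satisfied demands, and using the costs $c_t$.

The following facts are immediate. The components that occur form a laminar family, and those containing a fixed vertex grow by at most $t$ in total up to time $t$. The function $N$ is nonincreasing and right-continuous. The instance $I_t$ has $N(t)$ terminals and positive edge costs, and $(I_s)_t=I_{s+t}$. Reduced costs are nonnegative, and every edge set $B$ satisfies
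\begin{equation}\label{eq:color}
c(B)=c_t(B)+\sum_Sy_S(t)\,|B\cap\delta(S)|.
\end{equation}
An optimal solution $F$ of $I$ gives a solution of $I_t$ of cost at most $c_t(F)$. Hence
\begin{equation}\label{eq:drop}
\OPT(I)-\OPT(I_t)\ge\sum_Sy_S(t)\,|F\cap\delta(S)|\ge Y(t).
\end{equation}

The next lemma is the usual reverse-deletion argument, with some trees bought in advance.

\begin{lemma}[Lifting]\label{lm:lift}
Let $H_1,\dots,H_r$ be trees in the graph of $I$, possibly single vertices, where $r\ge0$. Call a set \emph{touched} if it contains a vertex of one of them. Then $I$ reduces to $I_t$ at price
\[
\sum_{i=1}^rc(H_i)+2rt+2\sum_{S\text{ untouched}}y_S(t).
\]
\end{lemma}
\begin{proof}
Let $H=\bigcup_iH_i$, and let $F'$ be a solution of $I_t$. Scan the edges of $F'$, and then those of $A_t$ in reverse order of insertion. Delete an edge whenever the remaining edges, together with $H$, still solve $I$. Let $L$ be the set of surviving edges. We return $H\cup L$.

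Fix $s<t$, and call the components of $H\cup A_s$ \emph{nodes}. Each edge of $L\setminus A_s$ was scanned while all of $A_s$ was present, so it is indispensable in the solution $H\cup A_s\cup L$. Thus $L\setminus A_s$ is a forest on the nodes, and each leaf separates a demand. In particular, each leaf contains a member of $\cA(s)$. The other nonisolated nodes have degree at least $2$, so the nodes that contain a member of $\cA(s)$ have average degree at most $2$. At most $r$ of these nodes are touched, and each untouched one is itself a member of $\cA(s)$. Therefore
\[
\sum_{S\in\cA(s)}|L\cap\delta(S)|\le2r+2\,|\{S\in\cA(s):S\text{ untouched}\}|.
\]
Integrate over $s$, apply~\eqref{eq:color} to $L$, and use $c_t(L)\le c_t(F')$.
\end{proof}

With $r=0$ the price is $2Y(t)$. Once $N(t)=0$, this gives the \emph{moat growing solution}, which costs at most $2\OPT(I)$ by~\eqref{eq:drop}.

\subsection{Choosing a Window}

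Suppose that $I$ has no solution of cost $0$, so that $N(0)>0$. Let $t$ be the smallest positive time with
\[
t\,N(t)\le\eps^2\,Y(t).
\]
This inequality fails for small $t$ and holds once $N(t)=0$. The difference of its two sides is nondecreasing between insertions, so $t$ exists and is an insertion time. The procedure $\textsc{Window}(I)$ sets $s=t/k$ and returns $J=I_s$ and $T=t-s$.

\begin{definition}[Window Notation]
From now on, $c$ is the cost function of $J$. The growth of $S$ in the process on $J$ up to time $T$ is $y_S$, and $\ell=c_T$ is the corresponding reduced cost. The \emph{moats} are the members of $\cS=\{S:y_S>0\}$. We write $Y=\sum_Sy_S$, $n=n(J)$, and $N=n(J_T)$.
\end{definition}

Since $J$ has positive costs, $\{x\}$ is a moat for every terminal $x$ of $J$.

\begin{lemma}\label{lm:window}
The instance $I$ reduces to $J$ at price $4\eps^2Y$, and $\OPT(J)\le\OPT(I)$. Moreover,
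\[
TN\le2\eps^2Y,\qquad Tn/k\le2\eps^2Y,\qquad n\le n(I),\qquad N\le n(I)/2 .
\]
\end{lemma}
\begin{proof}
Here $Y(\cdot)$ and $N(\cdot)$ refer to the process on $I$. For $0<z<t$ we have $N(z)>\eps^2Y(z)/z$, so $Y(z)/z^{\eps^2}$ is increasing. Hence $Y(s)\le k^{-\eps^2}Y(t)=\eps^2Y(t)$, and $Y=Y(t)-Y(s)\ge Y(t)/2$. Lemma~\ref{lm:lift} gives the price $2Y(s)\le4\eps^2Y$, and \eqref{eq:drop} gives $\OPT(J)\le\OPT(I)$.

Next, $TN\le tN(t)\le\eps^2Y(t)$ and $Tn/k\le sN(s)\le Y(s)\le\eps^2Y(t)$. Finally, $n\le N(0)\le n(I)$ and $N\le\eps^2Y(t)/t\le\eps^2N(0)$.
\end{proof}

\section{Piece Sampling}

The procedure $\textsc{SamplePieces}(J,T,\tau)$, with $\tau\in\{1/2,1\}$, chooses the trees that we pass to Lemma~\ref{lm:lift} when reducing $J$ to $J_T$.

\subsection{Algorithm}

Let $\Lambda$ be the smallest even integer with $\Lambda\ge\max(n,6)$, and put
\[
m=\tau\Lambda,\qquad g(z)=1-(1-z/\Lambda)^m\quad(0\le z\le\Lambda),\qquad u=1-g(1).
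\]
The function $g$ is concave and increasing, with $g(0)=0$. Thus $\bar g(z)=g(z)/z$, extended continuously to $0$, is nonincreasing. Using $(5/6)^6>1/3$ and $1-2/\Lambda\le(1-1/\Lambda)^2$, we get
\begin{equation}\label{eq:u}
\max(1/3,\,1-\tau)\le u\le\e^{-\tau},\qquad g(2)\ge1-u^2 .
\end{equation}

\begin{definition}[Piece]
A \emph{piece} $P$ consists of a nonempty set $X$ of at most $2k$ terminals and a moat $S_x\ni x$ for each $x\in X$. It \emph{claims} the vertices of $\bigcup_xS_x$. It \emph{hits} a moat $S$ if $X\cap S\ne\emptyset$, \emph{blocks} $S$ if $S\subseteq S_x$ for some $x$, and \emph{owns} $S$ if it does both.
\end{definition}

There are polynomially many pieces. By laminarity, a piece claims a vertex of $S$ exactly when it hits or blocks $S$. A piece may claim terminals outside $X$, which it does not connect.

For each piece we compute a number $\kappa_P$ and numbers $\theta_{P,S}\in[0,1]$, with $\theta_{P,S}=0$ unless $P$ owns $S$, such that
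\begin{equation}\label{eq:piece}
\st(X')\le\kappa_P+\sum_{S:\,S\cap X'\ne\emptyset}\theta_{P,S}\,y_S\qquad\text{for all }X'\subseteq X .
\end{equation}
We choose them by linear programming so as to minimize $\tau\kappa_P+(1-u)\sum_S\theta_{P,S}\,y_S$. Taking $X'=\emptyset$ shows that $\kappa_P\ge0$.

The covering program has variables $z_P\ge0$ and $b_S\ge0$. We abbreviate
\[
\beta_S=\sum_{P\text{ blocks }S}z_P,\qquad
o_S=\sum_{P\text{ owns }S}z_P,\qquad
a_S=\sum_P\theta_{P,S}\,z_P,\qquad
\hat b_S=\sum_{\substack{P\text{ hits }S\\ P\text{ does not block }S}}z_P,
\]
so that $a_S\le o_S\le\beta_S$. The program is
\begin{equation}\label{lp:pieces}
\begin{aligned}
\text{minimize}\quad&\tau\sum_P(\kappa_P+2T)z_P+\sum_{S\in\cS}y_S\bigl(2-(1-u)(2o_S+b_S-a_S)\bigr)\\
\text{subject to}\quad&b_S\le\hat b_S\quad\text{and}\quad b_S+2\beta_S\le2\qquad\text{for all }S\in\cS .
\end{aligned}
\end{equation}
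Every piece blocks a singleton moat and $\beta_S\le1$, so $\sum_Pz_P\le n\le\Lambda$.

Given an optimal solution, we make $m$ independent draws. Each draw is $P$ with probability $z_P/\Lambda$, and is empty with the remaining probability. When $P$ is drawn, let $X'$ consist of the terminals of $X$ that no earlier draw has claimed. If $X'\ne\emptyset$, we buy an optimal Steiner tree for $X'$. Lemma~\ref{lm:round} below makes the draws deterministic.

\subsection{Analysis of Piece Sampling}

We begin with the inequality needed for a single moat.

\begin{lemma}\label{lm:calc}
If $0\le a\le o\le\beta\le1$ and $0\le b\le2-2\beta$, then
\[
2(o+b)\,\bar g(\beta+b)-a\,\bar g(\beta)\ge(1-u)(2o+b-a).
\]
\end{lemma}
\begin{proof}
Since $\bar g(\beta)\ge g(1)=1-u$, it suffices to treat $a=o$. Put $s=\beta+b\in[\beta,2-\beta]$. The difference of the two sides is linear in $o$, so we check $o=0$ and $o=\beta$.

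For $o=0$ the difference is $b\,(2\bar g(s)-g(1))$. This is nonnegative because $2\bar g(s)\ge g(2)\ge g(1)$.

For $o=\beta$ the difference is $2g(s)-g(\beta)-s\,g(1)$. This is concave in $s$, so we check the two endpoints. At $s=\beta$ it equals $g(\beta)-\beta g(1)\ge0$. For $s=2-\beta$, let $\xi=1-\beta$ and $\zeta=g(2)-g(1)$. Concavity gives $g(1+\xi)\ge g(1)+\xi\zeta$ and $g(1-\xi)\le g(1)-\xi\zeta$, so the difference is at least $\xi(3\zeta-g(1))$. By~\eqref{eq:u}, $\zeta\ge u(1-u)\ge g(1)/3$.
\end{proof}

\begin{lemma}\label{lm:round}
The draws can be chosen deterministically in polynomial time so that $J$ reduces to $J_T$ at a price no larger than the optimal value of~\eqref{lp:pieces}.
\end{lemma}
\begin{proof}
For a moat $S$, let $\theta^S=\theta_{P,S}$ for the first draw $P$ that blocks $S$, and let $\theta^S=0$ if there is none. Let $\chi_S=1$ if some draw hits or blocks $S$ and the first such draw hits $S$. Otherwise let $\chi_S=0$. Define
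\[
\Psi=\sum_{\text{nonempty draws }P}(\kappa_P+2T)+\sum_{S\in\cS}y_S\bigl(\theta^S+2-2\chi_S\bigr).
\]
We bound each tree that we buy by~\eqref{eq:piece}. A draw incurs the term $\theta_{P,S}\,y_S$ only if it blocks $S$ and finds an unclaimed terminal in $S$, so only the first draw that blocks $S$ can incur it. If $\chi_S=1$, some draw hits $S$ while no vertex of $S$ is claimed, so $S$ is touched. Hence the price in Lemma~\ref{lm:lift} is at most $\Psi$.

The expected number of draws of $P$ is $\tau z_P$. In a family of pieces of total weight $z$, the first member to be drawn is $P$ with probability $z_P\,\bar g(z)$. Therefore
\[
\EE[\theta^S]=a_S\,\bar g(\beta_S),\qquad
\EE[\chi_S]=\frac{o_S+\hat b_S}{\beta_S+\hat b_S}\;g(\beta_S+\hat b_S)\ge(o_S+b_S)\,\bar g(\beta_S+b_S).
\]
The inequality holds because both factors are nondecreasing in $\hat b_S$; it is trivial if $\beta_S+b_S=0$. By Lemma~\ref{lm:calc}, $\EE[\Psi]$ is at most the objective value of~\eqref{lp:pieces}. The same formulas, with fewer draws, give the expectation of $\Psi$ conditioned on any initial sequence of draws. We can thus fix the draws one by one without increasing it.
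\end{proof}

Next, we bound the value of the program by any system of subtrees of a solution.

\begin{lemma}\label{lm:sample}
Let $F$ be a solution of $J$, and put $d(S)=|F\cap\delta(S)|$. Let $Q_1,\dots,Q_r$ be edge-disjoint subtrees of $F$, and let $X_i\subseteq V(Q_i)$ be disjoint nonempty sets of at most $2k$ terminals. Put $Q^*=\bigcup_iQ_i$, $X^*=\bigcup_iX_i$, and $d^*(S)=|Q^*\cap\delta(S)|$. Then \textsc{SamplePieces} reduces $J$ to $J_T$ at price at most
\[
\tau\,\ell(Q^*)+\sum_{S\in\cS}y_S\,p(S)+3rT,
\qquad\text{where}\quad
p(S)=\begin{cases}
1+\e^{-\tau}&\text{if }S\cap X^*\ne\emptyset,\ d(S)=1,\\
2\e^{-\tau}+\tau d^*(S)&\text{if }S\cap X^*\ne\emptyset,\ d(S)\ge2,\\
2+\tau d^*(S)&\text{if }S\cap X^*=\emptyset .
\end{cases}
\]
\end{lemma}
\begin{proof}
For $x\in X_i$, let $S_x$ be the largest moat that contains $x$ and is disjoint from $X^*\setminus X_i$. This defines pieces $P_1,\dots,P_r$. Give them weight $1$, and give all other pieces weight $0$.

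No moat is blocked by two of these pieces. Otherwise two moats $S_x$ and $S_{x'}$ of different pieces would be nested, and the larger would contain both $x$ and $x'$. A moat that meets exactly one $X_i$ is owned by $P_i$. A moat that meets at least two is hit by at least two pieces and blocked by none. Set $b_S=2$ for moats of the last kind and $b_S=0$ for all others. This solution is feasible. It has $2o_S+b_S=2$ if $S$ meets $X^*$, and $2o_S+b_S=0$ otherwise.

Call $S$ \emph{thin for $i$} if $P_i$ owns $S$ and $Q_i$ has exactly one edge in $\delta(S)$. Let $X'\subseteq X_i$, and let $Q'$ be the minimal subtree of $Q_i$ containing $X'$. If $S$ is thin for $i$ and disjoint from $X'$, then $Q'$ avoids $\delta(S)$, since otherwise it would have a leaf in $S$. Applying~\eqref{eq:color} to $Q_i\setminus Q'$ shows that \eqref{eq:piece} holds for $P_i$ with $\theta_{P_i,S}=1$ on the moats thin for $i$, with $\theta_{P_i,S}=0$ elsewhere, and with
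\[
\kappa_{P_i}=c(Q_i)-\sum_{S\text{ thin for }i}y_S .
\]
The numbers chosen by the algorithm give $P_i$ an objective coefficient that is no larger.

Expanding $c(Q^*)$ by~\eqref{eq:color}, we find that the optimal value of~\eqref{lp:pieces} is at most $\tau\ell(Q^*)+2rT+\sum_Sy_S\,p'(S)$. Here $p'(S)=2+\tau d^*(S)$ if $S$ misses $X^*$, and otherwise
\[
p'(S)=2u+\tau d^*(S)-(\tau-1+u)\cdot\mathbf 1[S\text{ is thin for some }i].
\]
By~\eqref{eq:u}, $p'(S)\le p(S)$ in the second and third cases of the statement.

In the first case, suppose that $S$ contains no $X_i$ entirely. Then each $Q_i$ with $X_i\cap S\ne\emptyset$ uses the only edge of $F\cap\delta(S)$. So there is exactly one such $i$, the moat is thin for it, and $p'(S)=1+u\le p(S)$. If $S$ contains some $X_i$, then $p'(S)\le2u+1\le p(S)+1$. The moats that contain some $X_i$ have total growth at most $rT$. Lemma~\ref{lm:round} completes the proof.
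\end{proof}

\subsection{Approximation for Steiner Tree: Proof of Theorem~\ref{thm:tree}}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
We show by induction on $n(I)$ that Algorithm~\ref{alg:tree} has factor $1+1/\e+8\eps$. Contraction turns a Steiner Tree instance into another one. If $n\le k$, the cost is at most $\OPT(J)+4\eps^2Y\le(1+4\eps^2)\OPT(I)$ by Lemma~\ref{lm:window} and~\eqref{eq:drop}.

Assume that $n>k$. Put $T'=T+T/\eps$ and $D=\OPT(J)-\OPT(J_{T'})$, so that $Y\le D$. It suffices to show that $I$ reduces to $J_{T'}$ at price at most $(1+1/\e+8\eps)D$. Let $F$ be an optimal tree for $J$, and put $d(S)=|F\cap\delta(S)|$. We first find $F_0\subseteq F$ such that the terminals lie in at most $1+\eps D/T$ components of $F_0$, and
\begin{equation}\label{eq:treeD}
D\ge\ell(F_0)+\sum_{S\in\cS}y_S\,d(S).
\end{equation}

If $J_{T'}$ has no demands, then $D=c(F)$ and we take $F_0=F$. Otherwise, consider the process on $J$. By~\eqref{eq:drop}, some $t\in[T,T']$ has $\sum_{S\in\cA(t)}d(S)\le\eps D/T$. Let $F_0$ consist of the edges of $F$ with both ends in one component at time $t$. These edges disappear in $J_{T'}$, so $\OPT(J_{T'})\le\ell(F)-\ell(F_0)$, which gives~\eqref{eq:treeD}. At time $t$, no component holds all terminals, so each terminal lies in an active one. Thus a component of $F_0$ with a terminal lies inside some $S\in\cA(t)$, and an edge of the tree $F$ leaves it. This edge is not in $F_0$, so it belongs to $\delta(S)$. Hence there are at most $\sum_{S\in\cA(t)}d(S)$ such components.

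Apply Lemma~\ref{lm:split} to these components. We obtain $r\le1+\eps D/T+n/k\le\eps D/T+2n/k$ subtrees, whose sets $X_i$ contain all terminals. In Lemma~\ref{lm:sample} with $\tau=1$, every moat meets $X^*$, so $p(S)\le(1+1/\e)\,d(S)$. By~\eqref{eq:treeD} and Lemma~\ref{lm:window}, $J$ reduces to $J_T$ at price at most
\[
(1+1/\e)D+3rT\le(1+1/\e)D+3\eps D+12\eps^2Y .
\]
Reducing $I$ to $J$ costs $4\eps^2Y$. Reducing $J_T$ to $J_{T'}$ costs at most $2NT/\eps\le4\eps Y$ by Lemma~\ref{lm:lift}. The total is at most $(1+1/\e+7\eps+16\eps^2)D$, as required.

Each call at least halves the number of terminals. It also multiplies the common denominator of the costs by at most $2^{O(|V|)}k$, where $V$ is the vertex set. The running time is therefore polynomial.
\end{proof}

\section{Structural Results on the Optimal Solution}

We return to Steiner Forest. Fix an optimal solution $F$ of $J$, which is a forest, and put $d(S)=|F\cap\delta(S)|$ and $\Delta=\ell(F)-\OPT(J_T)\ge0$. By~\eqref{eq:color},
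\begin{equation}\label{eq:D0}
\OPT(J)-\OPT(J_T)=\sum_{S\in\cS}y_S\,d(S)+\Delta .
\end{equation}
Only $\Delta$ is available to pay for the reduced cost of the edges that we charge, and $\Delta$ can be much smaller than $\ell(F)$. The following lemma finds a subforest that we can afford.

\begin{lemma}\label{lm:cut}
There is a set $F_0\subseteq F$ such that:
\begin{enumerate}
\item[(i)] $F_0$ contains every edge of $F$ with both ends in one component at time $T$;
\item[(ii)] $\ell(F_0)\le\frac{18}{7}\Delta$;
\item[(iii)] at most $28N$ components of $F_0$ separate a demand, counting isolated vertices as components.
\end{enumerate}
\end{lemma}

\subsection{Backbone and Bypasses}

Let $\Gamma$ be the multigraph whose \emph{nodes} are the components at time $T$ and whose edges are those of $F$, with loops retained and with lengths $\ell$. Let $R$ be the set of its $N$ active nodes.

\begin{definition}[Backbone]
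The \emph{backbone} $B\subseteq F$ is a shortest edge set that connects every two nodes of $R$ that are connected in $\Gamma$, chosen minimal under inclusion. A \emph{junction} is a node that lies in $R$ or has degree at least $3$ in $B$. The junctions divide $B$ into paths, called \emph{segments}.
\end{definition}

The backbone is a forest with all leaves in $R$, and each component of $\Gamma$ contains at most one of its trees. There are at most $2N$ junctions, and hence at most $2N$ segments. Since $B$ solves $J_T$, we have $\ell(F\setminus B)\le\Delta$.

\begin{definition}[Bypass]
A \emph{bypass} is a component of $\Gamma-B$, possibly a single node. It is \emph{shared} if it meets at least two segments. Suppose that a bypass $U$ meets a segment $\sigma$. Then $\spn(U,\sigma)$ is the minimal subpath of $\sigma$ that contains all nodes of $U$ on $\sigma$. We fix one such node $v(U,\sigma)$, and let $\tail(U,\sigma)$ be the shorter of the two subpaths from it to an end of $\sigma$.
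\end{definition}

\begin{lemma}\label{lm:exchange}
Every bypass $U$ satisfies $\sum_\sigma\ell(\spn(U,\sigma))\le\ell(U)$. If $U$ is shared, then also $\sum_\sigma\ell(\tail(U,\sigma))\le2\ell(U)$. Both sums range over the segments that $U$ meets.
\end{lemma}
\begin{proof}
Add $U$ to $B$ and delete the edges of all its spans. The two ends of every segment remain connected, so the first bound follows from the choice of $B$.

For the second bound, note that all segments met by $U$ lie in one tree of $B$. Let $\sigma_0$ be one with the shortest tail, and root this tree at $v_0=v(U,\sigma_0)$. Add $U$ to $B$. On every other segment $\sigma$ met by $U$, delete the edges between $v(U,\sigma)$ and the end of $\sigma$ nearer the root. A walk from a junction towards the root either reaches $v_0$ or stops at a node $v(U,\sigma)$, which $U$ connects to $v_0$. The junctions of the tree thus remain connected, and the deleted length is at most $\ell(U)$. Hence the tails on the segments other than $\sigma_0$ have total length at most $\ell(U)$. The tail on $\sigma_0$ is no longer than any of them.
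\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:cut}]
On each segment $\sigma$, list the shared bypasses that meet it by decreasing tail length. For the first six, \emph{mark} the node $v(U,\sigma)$. For all later ones, \emph{select} the tail. Let $F_0$ consist of $F\setminus B$, all spans, and all selected tails. Part~(i) holds because $B$ has no loops.

The union of the selected tails on $\sigma$ is at most twice as long as the seventh tail. This is at most $2/7$ of the total length of the listed tails. By Lemma~\ref{lm:exchange},
\[
\ell(F_0)\le\Bigl(1+1+\frac47\Bigr)\ell(F\setminus B)\le\frac{18}7\Delta,
\]
which is~(ii).

For~(iii), put $E^*=F\setminus F_0\subseteq B$. Let $e$ and $e'$ be consecutive edges of $E^*$ along a segment $\sigma$, and suppose that the subpath $\pi$ strictly between them has no marked node. We claim that $\cD(e)=\cD(e')$.

If a bypass $U$ meets $\pi$, then $\spn(U,\sigma)\subseteq\pi$, since spans avoid $E^*$. If $U$ were shared, then $v(U,\sigma)\in\pi$ would be marked, or its selected tail would contain $e$ or $e'$. So $U$ is not shared, and it meets segments only inside $\pi$. Let $W$ be the union of the bypasses that meet $\pi$. The only edges of $F$ leaving $W$ are $e$ and $e'$. Every node of $R$ in this component of $\Gamma$ is an end of a segment, so $W$ is a union of inactive components and separates no demand. The path of any demand therefore uses both or neither of $e$ and $e'$, which proves the claim.

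Consequently, the edges of $E^*$ on one segment have at most seven distinct sets $\cD(e)$. Grouping $E^*$ by the value of $\cD(e)$ gives at most $14N$ classes. If a class has $\cD(e)\ne\emptyset$, then its edges all lie on the path of one demand. Call the two end vertices of the minimal path of $F$ containing such a class its \emph{extremes}.

Now let a component $K$ of $F_0$ separate a demand. Follow the path of this demand from its vertex in $K$, and let $e$ be the first edge of $E^*$ on it. The whole class of $e$ lies on this path, and $e$ comes first. So the end of $e$ in $K$ is an extreme. There are at most $28N$ extremes, which gives~(iii).
\end{proof}

\subsection{Classifying the Components}

\begin{definition}[Small and Large Components]
A component of $F_0$ is \emph{small} if it separates no demand and has at most $k$ terminals. Otherwise it is \emph{large}. Let $F_{\rm s}$ and $F_{\rm l}$ be the edge sets of the small and of the large components. Let $d_{\rm s}(S)$ and $d_{\rm l}(S)$ count their edges in $\delta(S)$.
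\end{definition}

There are at most $28N+n/k$ large components. Lemma~\ref{lm:split} divides them into $r\le28N+2n/k$ subtrees, and Lemma~\ref{lm:window} gives $3rT\le180\eps^2Y\le\eps Y$. From now on, $p(S)$ is the quantity of Lemma~\ref{lm:sample} for these subtrees and $\tau=1/2$. Thus $X^*$ is the set of terminals in large components, and $d^*(S)\le d_{\rm l}(S)$. The price $\rho_0$ at which $\textsc{SamplePieces}(J,T,1/2)$ reduces $J$ to $J_T$ satisfies
\begin{equation}\label{eq:rho0}
\rho_0\le\tfrac12\ell(F_{\rm l})+\sum_{S\in\cS}y_S\,p(S)+\eps Y .
\end{equation}

\section{Autarkic Sets}

Piece sampling was compared only with the large components. This section deals with the small ones. Fix a rational number $\alpha\in[\varphi,\varphi+\eps]$, and put $M=\eps^{-4}$.

\subsection{Algorithm}

\begin{definition}[Cover]
A set $X$ of terminals \emph{covers} a moat $S$ if it contains both vertices of every demand that $S$ separates. A family covers $S$ if one of its members does. For a family $\cX$ of terminal sets, $J-\cX$ is obtained from $J$ by deleting every demand that lies inside a member of $\cX$.
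\end{definition}

Buying a tree for each member reduces $J$ to $J-\cX$ at price $\st(\cX)=\sum_{X\in\cX}\st(X)$.

The procedure $\textsc{AutarkicSets}(J,T)$ solves the following program, in which $X$ ranges over the sets of at most $k$ terminals:
\begin{equation}\label{lp:aut}
\begin{aligned}
\text{maximize}\quad&\alpha\sum_{S\in\cS}y_S\,q_S-\sum_X\st(X)\,z_X\\
\text{subject to}\quad&q_S\le\sum_{X\text{ covers }S}z_X\quad\text{for all }S\in\cS,\qquad 0\le q,z\le1 .
\end{aligned}
\end{equation}
It then returns the families given by the next lemma.

\begin{lemma}\label{lm:families}
Let $\mathrm{LP}$ be the optimal value of~\eqref{lp:aut}. In deterministic polynomial time we can find families $\cX_1,\dots,\cX_M$ of sets of at most $k$ terminals such that
\[
\Phi:=\alpha\sum_{S\in\cS}y_S\min(Z_S,\eps)-\frac1M\sum_{i=1}^M\st(\cX_i)\ge\eps\,\mathrm{LP}-\alpha\eps^2Y,
\]
where $Z_S$ is the fraction of the families that cover $S$.
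\end{lemma}
\begin{proof}
Put each $X$ into each $\cX_i$ independently with probability $\eps z_X$. Then
\[
\EE[Z_S]\ge1-\e^{-\eps q_S}\ge\eps q_S-\eps^2/2 .
\]
Since $Z_S$ is an average of $M$ independent indicators, its standard deviation is at most $1/(2\sqrt M)=\eps^2/2$. Hence $\EE[\min(Z_S,\eps)]\ge\eps q_S-\eps^2$, and the bound holds in expectation. After some choices are fixed, the $M$ indicators for $S$ remain independent and their probabilities are explicit. So we can compute the conditional expectation of $\Phi$ and fix the choices one by one without decreasing it.
\end{proof}

\subsection{Cost Analysis}

\begin{definition}[Private Edge]
An edge $e\in F\cap\delta(S)$ is \emph{private} to the moat $S$ if $S$ separates every demand in $\cD(e)$. Let $\pr(S)=1$ if $S$ has a private edge, and $\pr(S)=0$ otherwise. Let $\cov(S)=1$ if the terminal set of some small component covers $S$, and $\cov(S)=0$ otherwise.
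\end{definition}

For $1\le i\le M$, put $\rho_i=\st(\cX_i)$ and $D_i=\OPT(J)-\OPT(J-\cX_i)\ge0$.

\begin{lemma}\label{lm:aut}
We have
\[
\frac1{\alpha\eps M}\sum_{i=1}^M(\alpha D_i-\rho_i)\ge\sum_{S\in\cS}y_S\Bigl(\cov(S)+\pr(S)-1-\frac{d_{\rm s}(S)}{\alpha}\Bigr)-\frac{\ell(F_{\rm s})}{\alpha}-\eps Y .
\]
\end{lemma}
\begin{proof}
Delete from $F$ the private edges of all moats covered by $\cX_i$. No demand of $J-\cX_i$ uses them, so what remains solves $J-\cX_i$. Applying~\eqref{eq:color} to the deleted edges gives $D_i\ge\sum_Sy_S\pr(S)$, where the sum is over the moats covered by $\cX_i$. Averaging over $i$,
\[
\frac1M\sum_{i=1}^M(\alpha D_i-\rho_i)\ge\alpha\sum_Sy_S\pr(S)Z_S-\frac1M\sum_{i=1}^M\rho_i\ge\Phi-\alpha\eps\sum_Sy_S\bigl(1-\pr(S)\bigr).
\]
Setting $z_X=1$ for the terminal sets of the small components, and $q_S=\cov(S)$, shows that $\mathrm{LP}\ge\alpha\sum_Sy_S\cov(S)-c(F_{\rm s})$. Now apply Lemma~\ref{lm:families}, expand $c(F_{\rm s})$ by~\eqref{eq:color}, and divide by $\alpha\eps$.
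\end{proof}

\section{Approximation for Steiner Forest: Proof of Theorem~\ref{thm:forest}}

We first combine the bounds of the two procedures on a single moat. Put $\lambda=1/\varphi=\varphi-1$. Each of $1/2$, $\e^{-1/2}$, and $1/\alpha$ is at most $\lambda$.

\begin{lemma}\label{lm:moat}
Every moat $S$ satisfies
\[
p(S)+\frac{d_{\rm s}(S)}\alpha+1-\cov(S)-\pr(S)\le\varphi\,d(S).
\]
\end{lemma}
\begin{proof}
We always have $p(S)\le2+d_{\rm l}(S)/2$, and hence
\begin{equation}\label{eq:generic}
p(S)+d_{\rm s}(S)/\alpha\le2+\lambda\,d(S).
\end{equation}
This settles the case $d(S)\ge3$, and the case $d(S)=2$ with a private edge. See the first two rows of Table~\ref{tab:cases}.

For the other cases, call a component of $F_0$ an \emph{exit} if it contains the end inside $S$ of an edge of $F\cap\delta(S)$. By Lemma~\ref{lm:cut}(i), all edges of $F$ inside $S$ belong to $F_0$. Thus, for each demand that $S$ separates, the vertex in $S$ lies in an exit. This has two consequences.
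\begin{itemize}
\item If there is only one exit and it is small, then it contains both vertices of each such demand. So $\cov(S)=1$.
\item If all exits are large, then $d_{\rm s}(S)=0$ and $S$ meets $X^*$.
\end{itemize}
If $d(S)=1$, there is only one exit, and the only edge is private. This gives the third and fourth rows.

Finally, let $F\cap\delta(S)=\{e,e'\}$ with no private edge. Some demand in $\cD(e)$ is not separated by $S$, so its path uses both $e$ and $e'$. If its vertices lie outside $S$, the path joins $e$ to $e'$ inside $S$, and the two exits coincide. If its vertices lie inside $S$, each exit contains one of them. Then the exits either coincide, or both separate this demand and are large. In every case there is a single small exit or all exits are large. This gives the last two rows.
\end{proof}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{llll}
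\toprule
Case & $p+d_{\rm s}/\alpha$ at most & $1-\cov-\pr$ at most & Sum\\
\midrule
$d\ge3$ & $2+\lambda d$ & $1$ & $\le d+\lambda d=\varphi d$\\
$d=2$, private edge & $2+2\lambda$ & $0$ & $=2\varphi$\\
$d=1$, small exit & $2+\lambda$ & $-1$ & $=\varphi$\\
$d=1$, large exit & $1+\e^{-1/2}$ & $0$ & $<1.607<\varphi$\\
$d=2$, no private edge, small exit & $2+2\lambda$ & $0$ & $=2\varphi$\\
$d=2$, no private edge, large exits & $2\e^{-1/2}+1$ & $1$ & $<3.214<2\varphi$\\
\bottomrule
\end{tabular}
\caption{\emph{Cases of Lemma~\ref{lm:moat}.} The rows with large exits use the definition of $p$. All other rows use~\eqref{eq:generic}.}
\label{tab:cases}
\end{table}

Write $J^0=J_T$ and $J^i=J-\cX_i$ for the instances on which Algorithm~\ref{alg:main} recurses, and put $D_0=\OPT(J)-\OPT(J^0)$. We average over these instances with the weights
\[
w_0=\frac{\alpha\eps}{1+\alpha\eps}\ge\eps,\qquad w_1=\dots=w_M=\frac{w_0}{\alpha\eps M},
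\]
which sum to $1$. Let $\alpha'=\alpha+6\eps$.

\begin{lemma}\label{lm:step}
We have $\displaystyle 4\eps^2Y+\sum_{i=0}^Mw_i\bigl(\rho_i+\alpha'\OPT(J^i)\bigr)\le\alpha'\OPT(J)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:D0} and~\eqref{eq:rho0},
\[
\alpha D_0-\rho_0\ge\sum_Sy_S\bigl(\alpha\,d(S)-p(S)\bigr)+\alpha\Delta-\tfrac12\ell(F_{\rm l})-\eps Y .
\]
Add the inequality of Lemma~\ref{lm:aut}. The coefficient of each $y_S$ is nonnegative by Lemma~\ref{lm:moat}, so
\[
\frac1{w_0}\sum_{i=0}^Mw_i(\alpha D_i-\rho_i)\ge\alpha\Delta-\lambda\,\ell(F_0)-2\eps Y\ge-2\eps Y .
\]
The last step uses Lemma~\ref{lm:cut}(ii) and $18\lambda/7<1.59<\alpha$. Since $4\eps^2Y\le4\eps w_0Y$, $Y\le D_0$, and all $D_i$ are nonnegative,
\[
4\eps^2Y+\sum_{i=0}^Mw_i\rho_i\le\alpha\sum_{i=0}^Mw_iD_i+6\eps w_0Y\le\alpha'\sum_{i=0}^Mw_iD_i .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
We show by induction on $h$ that $\textsc{Main}(I,h)$ returns a solution of cost at most
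\[
\bigl(\alpha'+2\,n(I)\,(1-\eps/2)^h\bigr)\OPT(I).
\]
If $h=0$ or $\OPT(I)=0$, this holds because the moat growing solution is a $2$-approximation. Otherwise, the cheapest of the $M+1$ solutions costs at most their weighted average, and lifting it to $I$ adds at most $4\eps^2Y$. By induction, Lemma~\ref{lm:step}, and $\OPT(J^i)\le\OPT(J)\le\OPT(I)$, the cost is at most
\[
\alpha'\OPT(I)+2(1-\eps/2)^{h-1}\OPT(I)\sum_{i=0}^Mw_i\,n(J^i).
\]
Lemma~\ref{lm:window} gives $n(J^0)\le n(I)/2$ and $n(J^i)\le n(I)$. So the last sum is at most $(1-w_0/2)\,n(I)\le(1-\eps/2)\,n(I)$, which completes the induction.

Run the algorithm with $h=\lceil(2/\eps)\ln(2n(I)/\eps)\rceil$. Its factor is at most $\alpha'+\eps\le\varphi+8\eps$. The recursion has constant branching and logarithmic depth, so it makes polynomially many calls. As in the proof of Theorem~\ref{thm:tree}, all numbers have polynomial length, and each call takes polynomial time.
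\end{proof}

\end{document}
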